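\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb}
\newtheorem*{Th}{Theorem}
\newtheorem*{Proposition}{Proposition}
\newtheorem*{CrA}{Corollary 1}
\newtheorem*{CrB}{Corollary 2}
\newtheorem*{LemA}{Lemma A}
\newtheorem{Lem}{Lemma}
\DeclareMathOperator{\Ax}{Ax}
\DeclareMathOperator{\diam}{diam}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HH}{\mathbb H}
\newcommand{\wH}{\widetilde H}

\begin{document}

\title{On the homology of groups of large odd exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Kan--Thurston theorem is proved in the class of groups of odd exponent
$n \gg 1$. A connected CW complex $X$ receives an acyclic map from the
classifying space of a group of exponent $n$ if and only if every loop in $X$
extends over the classifying space of the cyclic group of order $n$. In
particular, every simply connected complex has the integral homology of a group
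of exponent $n$. In addition, every group of exponent $n$ embeds in an acyclic
group of exponent $n$. The lower bound for $n$ is an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Kan--Thurston theorem for periodic groups.

A group has {\em exponent} $n$ if it satisfies the law $x^n=1$. We write $C_n$
for the cyclic group of order $n$ and $BG$ for a connected aspherical CW complex
with fundamental group $G$. Homology has integer coefficients. A map $f:W\to X$
of connected CW complexes is {\em acyclic} if its homotopy fibre has the homology
of a point. Such a map induces isomorphisms on homology and an epimorphism on
fundamental groups, and it exhibits $X$ as a plus construction on $W$. A group
$G$ is {\em acyclic} if $BG$ has the homology of a point.

Kan and Thurston \cite{KT76} proved that every connected complex $X$ receives an
acyclic map from some $BG$. Their construction and its refinements
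\cite{BDH80}, \cite{L13} rest on amalgamated products, and so produce elements
of infinite order. This leads to the question of which complexes $X$ arise when
$G$ is required to be periodic, or to have a given exponent. Can such a group,
for instance, have the homology of a sphere?

For locally finite groups there are severe restrictions. A nontrivial finite
group has nonzero homology in infinitely many degrees \cite{Sw60}, and so does a
locally finite group which is not acyclic \cite{BK01}. The $i$th homology group,
$i\ge1$, of a finite group of exponent $n$ is annihilated by a number depending
only on $i$ and $n$ \cite{Mo26}.

One restriction holds for all groups of exponent $n$. Let $\iota:S^1\to BC_n$
represent a generator of $C_n$, and consider the following condition on $X$.
\begin{enumerate}
\item[$(*)$] Every map $S^1\to X$ is homotopic to the composition of $\iota$
with a map $BC_n\to X$.
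\end{enumerate}

\begin{Proposition}
Let $BG\to X$ be an acyclic map. If $G$ has exponent $n$, then $X$ satisfies
$(*)$. If $G$ is periodic and $X$ is finite-dimensional, then $X$ is simply
connected.
\end{Proposition}

Our main result says that for large odd $n$ there is no restriction other than
$(*)$.

\begin{Th}
There is an integer $n_0$ such that the following holds for all odd $n\ge n_0$.
Let $X$ be a connected CW complex satisfying $(*)$, let $G$ be a group of
exponent $n$, and let $f:BG\to X$ be any map. Then $G$ embeds in a group $H$ of
exponent $n$ so that $f$ extends to an acyclic map $BH\to X$. If $G$ and $X$
are countable, then $H$ can be taken countable.
\end{Th}

We kill the homology classes of the fibre of $f$ one at a time. To kill a class,
we attach a negatively curved substitute for a cone. This is a variant of
Gromov's relative hyperbolization \cite{G87}, \cite{DJW01} in its strict form
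\cite{CD95}, \cite{B07}, with large pieces as in \cite{On20}. We then return to
exponent $n$ by the method of Delzant and Gromov \cite{DG08}, in the form given
by Coulon \cite{C16}.

Two points need care. First, one exponent must serve for classes of all degrees.
As in \cite{CG19}, this is achieved by producing actions on hyperbolic spaces
with uniform parameters. Second, the map to $X$ must survive the passage to the
periodic quotient. For this we follow the classifying space through Coulon's
induction, using the rotating families of \cite{DGO17}. The underlying property
of normal closures goes back to Cohen and Lyndon \cite{CL63} and was applied to
the cohomology of Dehn fillings in \cite{S20}, \cite{PS24}.

Here are two consequences of Theorem. In both of them $n\ge n_0$ is odd.

\begin{CrA}
Every simply connected CW complex receives an acyclic map from the classifying
space of a group of exponent $n$. In particular, for arbitrary abelian groups
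$A_2,A_3,\dots$ there is a perfect group $H$ of exponent $n$ with
$H_i(H)\cong A_i$ for all $i\ge2$.
\end{CrA}

\begin{CrB}
Every group of exponent $n$ embeds in an acyclic group of exponent $n$.
\end{CrB}

Thus every sphere $S^d$, $d\ge2$, has the homology of a countable group of
exponent $n$. By Proposition and Corollary 1, a connected finite-dimensional
complex is a plus construction on the classifying space of a periodic group if
and only if it is simply connected.

Arbitrary homology in degrees at least two was realized by Berrick and Miller
\cite{BM92} in the much wider class of groups generated by torsion elements.
Torsion-free homology was known to occur in finite exponent, since the Schur
multiplier of a noncyclic finitely generated free Burnside group of large odd
exponent is free abelian of countable rank \cite[\S31]{O89}. Corollary 2 is the
analog in exponent $n$ of the acyclic embedding theorem of \cite{KT76},
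\cite{BDH80}. We know of no earlier example of a nontrivial acyclic group of
finite exponent. Our groups are ascending unions, and we make no claim about
finite generation.

\section{Proving Theorem}

Fix $x_0\in X$. For a map $f:W\to X$, let $\Phi(f)$ be its homotopy fibre, the
space of pairs $(w,\omega)$ where $w\in W$ and $\omega$ is a path from $f(w)$ to
$x_0$. All aspherical complexes are understood to be connected. Theorem will be
obtained by iterating the following statement.

\begin{LemA}
There is an integer $n_0$ with the following property. Let $n\ge n_0$ be odd and
let $X$ satisfy $(*)$. Let $W$ be an aspherical complex whose fundamental group
$G$ has exponent $n$, let $f:W\to X$ be a map, and let
$z\in\wH_{k-1}(\Phi(f))$, $k\ge1$. Then there are an aspherical complex
$W'\supseteq W$ and an extension $f':W'\to X$ of $f$ such that

$(a)$ the group $\pi_1W'$ has exponent $n$, contains $G$ as a subgroup, and is
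generated by $G$ and finitely many other elements;

$(b)$ the image of $z$ in $\wH_{k-1}(\Phi(f'))$ is zero.
\end{LemA}

We begin with the geometric part of the proof. The next lemma is a weak form of
the construction of Charney and Davis \cite{CD95}.

\begin{Lem}
For all $k\ge1$ and $\ell>0$, there are a cocompact group $\Lambda$ of
orientation-preserving isometries of $\HH^k$ and a $\Lambda$-invariant family
$\mathcal H$ of hyperplanes, invariantly coloured by $1,\dots,k$, such that

$(a)$ every nontrivial element of $\Lambda$ moves every point by more than
$4\ell$;

$(b)$ two distinct members of $\mathcal H$ at distance less than $\ell$ have
different colours and meet at a right angle;

$(c)$ some point $o$ lies on $k$ members of $\mathcal H$.
\end{Lem}

{\em Proof.} For $k=1$, take the translations by multiples of $5\ell$ and one of
their orbits. Let $k\ge2$. The matrices over $\mathbb Z[\sqrt2]$ which preserve
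the form $-\sqrt2\,x_0^2+x_1^2+\dots+x_k^2$ and the upper sheet of its
hyperboloid form a cocompact lattice $\Lambda_0$ of isometries of $\HH^k$, see
\cite[\S6.4]{W15}. It contains the commuting reflections $r_i:x_i\mapsto-x_i$,
$1\le i\le k$, whose mirrors meet in a point $o$.

The group $\Lambda_0$ is finitely generated and linear, hence residually finite.
The elements which move some point by at most $4\ell$ fall into finitely many
conjugacy classes. So $\Lambda_0$ has an orientation-preserving normal subgroup
$\Lambda$ of finite index with property (a).

Let $\mathcal H$ consist of the $\Lambda$-translates of the mirrors of
$r_1,\dots,r_k$. The cosets $r_i\Lambda$ are distinct, because $r_ir_j$ fixes
$o$. Give a member of $\mathcal H$ the colour $i$ if its reflection lies in
$r_i\Lambda$.

Let $r,r'$ be the reflections in two members of $\mathcal H$ at distance less
than $\ell$. Some point is moved by at most $\ell$ by each of them, and hence by
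at most $4\ell$ by $rr'$ and by $(rr')^2$. If the colours agree, then
$rr'\in\Lambda$, so $r=r'$. If they differ, then $(rr')^2\in\Lambda$, so $r$ and
$r'$ commute and their mirrors are orthogonal. \qed
\smallskip

Let a group $\Gamma$ act by isometries on a complete CAT$(-1)$ space $Y$ with a
distinguished orbit, whose points are called {\em centres}. We say that the
action is $\rho$-{\em sparse} if the following hold.
\begin{enumerate}
\item[(S1)] Distinct centres are at distance at least $\rho$.
\item[(S2)] If $\gamma\ne1$ fixes a centre $c$, then $c\in[y,\gamma y]$ for all
$y\in Y$. In particular, $d(y,\gamma y)=2d(y,c)$.
\item[(S3)] If $\gamma$ fixes no centre, then $d(y,\gamma y)\ge\rho$ for all
$y\in Y$.
\end{enumerate}

\begin{Lem}
Let $P$ be the barycentric subdivision of a finite simplicial complex which is a
nonempty union of $(k-1)$-simplices. Let $W$ be an aspherical complex with
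fundamental group $G$, let $u:P\to W$ be a cellular map, and let $\rho>0$. Then
there is a finite complex $D\supseteq P$ such that

$(a)$ the homomorphism $\wH_{k-1}(P)\to\wH_{k-1}(D)$ is zero;

$(b)$ the complex $V=(W\cup_uD)\vee S^1\vee S^1$ is aspherical, and $G$ embeds
in $\Gamma=\pi_1V$;

$(c)$ the group $\Gamma$ has a non-elementary $\rho$-sparse action in which the
stabilizers of centres are the conjugates of $G$.
\end{Lem}

{\em Proof.} Apply Lemma 1 with $\ell=2(k+1)\rho$. The family $\mathcal H$ is
locally finite by Lemma 1(b). Let $Q$ be the closure of a component of
$\HH^k\setminus\bigcup\mathcal H$, chosen so that $o\in Q$. It is a convex
right-angled polyhedron. Its $\Lambda$-translates form a locally finite family,
so its stabilizer $\Lambda_Q$ acts on it cocompactly. Hence $M=Q/\Lambda_Q$ is a
compact oriented hyperbolic $k$-manifold with right-angled corners. For $x\in Q$,
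let $I(x)$ be the set of colours of the members of $\mathcal H$ through $x$.
This function descends to $M$, and the boundary of $M$ is the union of the sets
$\partial_iM=\{x: i\in I(x)\}$.

Colour the barycentre of an $(i-1)$-simplex by $i$. Let $\Omega$ be the set of
$(k-1)$-simplices of $P$; each has one vertex of every colour. For
$\sigma\in\Omega$ and a set of colours $I$, let $\sigma_I$ be the face of
$\sigma$, possibly empty, spanned by the vertices whose colours are {\em not} in
$I$. Put
$$
Z=(M\times\Omega)/\!\sim\,,\qquad\text{where }(x,\sigma)\sim(x,\sigma')
\text{ if }\sigma_{I(x)}=\sigma'_{I(x)} .
$$
All pairs $(o,\sigma)$ give one point of $Z$, which we again call $o$. Cutting
$Q$ by a Dirichlet tessellation for $\Lambda$ and subdividing, we make $Z$ a
finite connected piecewise hyperbolic simplicial complex with vertex $o$.

The link of $o$ in $Z$ is $P$ with its all-right spherical metric. More
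generally, the link of a point $(x,\sigma)$ is the spherical join of the round
sphere of dimension $k-|I(x)|-1$ with the link of $\sigma_{I(x)}$ in $P$. Since
$P$ is a flag complex, all these links are CAT$(1)$ by Gromov's lemma
\cite[II.5.18]{BH99}.

Let $D$ be the complement in $Z$ of a small open ball about $o$, and identify
the boundary of this ball with $P$. Orient the simplices of $P$ by the order of
the colours, and let $\zeta=\sum a_\sigma\sigma$ be a reduced $(k-1)$-cycle. For
every colour $i$ and every face $\tau$, the sum of the $a_\sigma$ with
$\sigma_{\{i\}}=\tau$ is zero. The copy of $\partial_iM\times\{\sigma\}$ in $Z$
depends only on $\sigma_{\{i\}}$. Therefore $\sum a_\sigma[M\times\{\sigma\}]$
is a $k$-cycle in $Z$. Its part in $D$ has boundary $\pm\zeta$, which proves (a).

Let $Z^+$ be $Z$ with two circles of length $\ell$ attached at $o$. The link
$P^+$ of $o$ in $Z^+$ consists of $P$ and four isolated points. Extend $u$ by
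sending these points to a vertex of $W$. Let $\widetilde P\to P^+$ be the
pullback along $u$ of the universal covering $\widetilde W\to W$. This is a
principal $G$-covering, possibly disconnected. Being a covering of a flag
complex, $\widetilde P$ is a flag complex, hence CAT$(1)$.

Consider the complex of groups over $Z^+$ whose local group at $o$ is $G$, with
local development the cone on $\widetilde P$, and whose other local groups are
trivial. Its twisting elements are the transition functions of
$\widetilde P\to P^+$. It has finitely many shapes, and its local developments
have curvature at most $-1$. By \cite[III.$\mathcal C$.4.17]{BH99}, such a
complex of groups is developable, and its simply connected development $Y$ is a
complete CAT$(-1)$ space. Thus a group $\Gamma\supseteq G$ acts on $Y$ with
quotient $Z^+$. Call the preimages of $o$ centres. Their stabilizers are the
conjugates of $G$, their links are copies of $\widetilde P$, and away from them
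$Y\to Z^+$ is a principal $\Gamma$-covering.

Remove small open balls about the centres, and glue in copies of $\widetilde W$
equivariantly along the map $\widetilde P\to\widetilde W$. Contractible pieces
have been replaced by contractible pieces, so the result is contractible. The
group $\Gamma$ acts on it freely with quotient $V$. This proves (b). The four
new directions at $o$ are isolated in the link, so the universal covering of the
wedge of the two circles embeds isometrically in $Y$. Hence the action is
non-elementary.

It remains to check (S1)--(S3). By Lemma 1(a),(b), the open $\rho$-ball about
$o$ in $Z^+$ is a cone on $P^+$. Its preimage in $Y$ is therefore a disjoint
union of open cones, one for each centre. A path of length less than $\rho$
starting at a centre stays in the corresponding cone. This gives (S1).

Let $1\ne\gamma\in G$. A path in $\widetilde P$ from a point $\xi$ to
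$\gamma\xi$ projects to an essential loop in the CAT$(1)$ space $P^+$, so its
length is at least $2\pi$. Hence, at the centre $c$ fixed by $G$, the angle
between $[c,y]$ and $[c,\gamma y]$ is $\pi$ for every $y\ne c$. This gives (S2).

To prove (S3), suppose that $d(y,\gamma y)<\rho$. We must show that $\gamma$
fixes a centre. If $[y,\gamma y]$ contains a centre $c$, then
$d(c,\gamma c)\le d(c,\gamma y)+d(y,c)<\rho$, and $\gamma c=c$ by (S1).
Otherwise $[y,\gamma y]$ projects to a loop $\alpha$ in $Z^+\setminus\{o\}$ of
length less than $\rho$. If $\alpha$ lies in one of the two open arcs, then
$\gamma=1$. So let $\alpha$ lie in $Z\setminus\{o\}$. By Lemma 1(a), its image
in $M$ lifts to a loop $\beta$ in $Q$.

Let $J_1,\dots,J_m$ be the members of $\mathcal H$ met by $\beta$. By Lemma
1(b), they are pairwise orthogonal and $m\le k$. Starting from $x=\beta(0)$,
project orthogonally onto $J_1,\dots,J_m$ in turn. The projection onto $J_i$
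does not increase distances and maps every hyperplane orthogonal to $J_i$ into
itself. So we arrive at a point $x'\in J_1\cap\dots\cap J_m$ with
$d(x,x')\le k\rho$. (If $m=0$, then $x'=x$.)

We claim that $x'\in Q$. A member $J$ of $\mathcal H$ which meets $[x,x']$ is at
distance less than $\ell$ from each $J_i$, so it is equal or orthogonal to
$J_i$. Hence each of our projections maps each closed half-space bounded by $J$
into itself, and the claim follows.

Let $\beta_t$, $0\le t\le1$, be the geodesic contraction of $\beta$ to $x'$ in
$Q$. A member of $\mathcal H$ through $\beta(s)$ contains $x'$. Conversely, a
member of $\mathcal H$ through an interior point of $[\beta(s),x']$ contains
this whole segment, because $Q$ lies on one side of it. So, for $t<1$, the
points $\beta_t(s)$ and $\beta(s)$ lie on the same members of $\mathcal H$, and
$I(x')\supseteq I(\beta(s))$. Keeping the coordinate in $\Omega$ unchanged, we
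thus obtain a well-defined homotopy $\alpha_t$ of $\alpha$ in $Z$, which avoids
$o$ for $t<1$.

The loop $\alpha_1$ lies in a finite fibre of $Z\to M$, so it is constant. If
its value is not $o$, then $\alpha$ is contractible in $Z\setminus\{o\}$, and
$\gamma=1$. If its value is $o$, lift the homotopy up to some $t$ close to $1$.
We see that $\gamma$ preserves one of the disjoint cones about the centres, and
so fixes a centre. Lemma 2 is proved. \qed
\smallskip

We turn to periodic quotients. Call an aspherical complex $V$ $n$-{\em tame} if
it is obtained by attaching cells of bounded dimension to a disjoint union of
aspherical subcomplexes, whose fundamental groups have exponent $n$ and inject
into $\pi_1V$. If $G$ has exponent $n$, then the complex $V$ of Lemma 2 is
$n$-tame.

\begin{Lem}
If $n$ is odd and $V$ is $n$-tame, then $\pi_1V$ has no involutions, and its
infinite virtually cyclic subgroups are cyclic.
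\end{Lem}

{\em Proof.} In the universal covering of $V$, collapse to a point each
component of the preimage of each distinguished subcomplex. These components are
contractible, so we get a contractible complex of finite dimension. The group
$\pi_1V$ acts on it freely away from the new vertices, whose stabilizers have
exponent $n$.

By Smith's theorem \cite[VII.10.5]{Br82}, the fixed set of an element of prime
order $p$ is acyclic mod $p$. It is therefore a single new vertex, and the
centralizer of this element has exponent $n$. In particular, $p\ne2$. An infinite
virtually cyclic group without involutions is an extension of a finite group $F$
by $\mathbb Z$. Since $F$ is centralized by an element of infinite order, it is
trivial. \qed
\smallskip

Let a group $\Gamma$ act by isometries on a $\delta$-hyperbolic length space
$S$. For $g\in\Gamma$, put
$$
[g]=\inf_{x\in S}d(x,gx),\qquad [g]^\infty=\lim_{m\to\infty}\tfrac1m\,d(x,g^mx).
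$$
The element $g$ is {\em loxodromic} if $[g]^\infty>0$. The set
$\{x:d(x,gx)<[g]+8\delta\}$ is $10\delta$-quasiconvex, and we denote its
$13\delta$-neighbourhood by $\Ax(g)$. A subgroup is {\em elementary} if its
limit set has at most two points.

Suppose that the action is WPD (weakly properly discontinuous), as every
acylindrical action is. Then a loxodromic element $h$ lies in a unique maximal
elementary subgroup $E(h)$. This subgroup is virtually cyclic and contains the
normalizer of $\la h^m\ra$ for every $m\ne0$. We need the notion of a
{\em primitive} loxodromic element only when $E(h)$ is cyclic, where it means
that $E(h)=\la h\ra$. For all this see \cite{C16}.

We use \cite[Proposition 6.1]{C16}, taking the normal subgroup there to be the
whole group, $\nu_0=1$, and $n_1$ fixed and large. It provides absolute positive
constants $\delta,L,A,\varepsilon,n_1$ and $\lambda<1$ with the following
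property; here $\delta$ exceeds the hyperbolicity constant of CAT$(-1)$ spaces.
Let $n\ge n_1$ be odd. Call a pair $(\Gamma,S)$ {\em admissible} if $\Gamma$ has
no involutions, $S$ is a $\delta$-hyperbolic length space, the action is WPD and
non-elementary, and the following hold.
\begin{enumerate}
\item[(A1)] For every loxodromic $h$, the holomorph of the maximal finite normal
subgroup of $E(h)$ has exponent $n$.
\item[(A2)] If $h$ is loxodromic and $\la g,h^{-1}gh\ra$ is an elementary
subgroup without loxodromic elements, then $\la g,h\ra$ is elementary.
\item[(A3)] If $[g],[g']\le L\delta$ and $\la g,g'\ra$ is not elementary, then
$\diam(\Ax(g)\cap\Ax(g'))\le A$.
\item[(A4)] $[h]^\infty\ge\varepsilon$ for every loxodromic $h$.
\end{enumerate}
Given an admissible pair, let $\mathcal P$ be the set of primitive loxodromic
elements $h$ with $[h]\le L\delta$, and put $N=\la h^n: h\in\mathcal P\ra$.
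Coulon's proposition asserts that there is an admissible pair
$(\Gamma/N,\bar S)$ such that
\begin{enumerate}
\item[(B1)] $[gN]^\infty\le\lambda[g]^\infty$ for all $g\in\Gamma$;
\item[(B2)] every non-loxodromic element of $\Gamma/N$ either has order dividing
$n$ or is the image of a non-loxodromic element of $\Gamma$.
\end{enumerate}

From now on, $\rho=\max\{3,\varepsilon,(L+35)\delta\}$.

\begin{Lem}
If $n\ge n_1$ is odd and $G$ has exponent $n$, then the action of $\Gamma$ on
$Y$ given by Lemma $2$ is admissible. Its non-loxodromic elements have orders
dividing~$n$.
\end{Lem}

{\em Proof.} In a CAT$(0)$ space we have $[g]^\infty=[g]$. By (S3), every element
either fixes a centre, and then has order dividing $n$, or satisfies
$[g]^\infty\ge\rho$. This gives (A4) and the last assertion.

Let us show that the action is acylindrical. Fix $R>0$, take $x,y\in Y$
sufficiently far apart in terms of $R$, and let $T$ be the set of elements which
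move both $x$ and $y$ by at most $R$. By (S1), there is a point $v\in[x,y]$
within $\rho$ of the midpoint and at distance at least $\rho/2$ from every
centre. By (S2) and (S3), distinct elements of $\Gamma$ send $v$ to points at
distance at least $\rho\ge3$. For $\gamma\in T$, convexity gives
$d(v,\gamma v)\le R$, and the CAT$(-1)$ inequality puts $\gamma v$ within
distance $1$ of $[x,y]$. Projecting these points to $[x,y]$, we find that
$|T|\le2R+3$.

Lemma 3 now gives (A1) and the absence of involutions.

Let $g,h$ be as in (A2), and suppose that $g\ne1$. Then $g$ fixes a centre $c$,
and $g'=h^{-1}gh$ fixes the centre $c'=h^{-1}c\ne c$. By (S2), the translates of
$[c',c]\cup[c,gc']$ under the powers of $gg'$ form a local geodesic, hence a
geodesic line. So $gg'$ is loxodromic, contrary to the assumption. Thus $g=1$,
and (A2) holds.

Finally, suppose that $[g],[g']\le L\delta$ and $y\in\Ax(g)\cap\Ax(g')$. Both
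elements move $y$ by at most $(L+34)\delta<\rho$. By (S2) and (S3), each of them
is trivial or fixes a centre at distance less than $\rho/2$ from $y$. By (S1),
there is at most one such centre. So $\la g,g'\ra$ is elementary, and (A3)
follows. \qed
\smallskip

Next we describe the effect of one step of Coulon's induction on the classifying
space. We need two results of Dahmani, Guirardel and Osin.

The first is \cite[Definition 6.22 and Proposition 6.23]{DGO17}. There are
absolute constants $a,\eta>0$ with the following property. Let a group act on a
$\delta'$-hyperbolic graph, and let $\mathcal R$ be a conjugation-invariant
family of subgroups. Let $10\delta'$-strongly quasiconvex subgraphs $Q_R$,
$R\in\mathcal R$, satisfy $gQ_R=Q_{gRg^{-1}}$. Suppose that every nontrivial
element of every $R$ moves every point by at least $t\ge a\delta'$. Suppose also
that for $R\ne R'$ the intersection of the $20\delta'$-neighbourhoods of $Q_R$
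and $Q_{R'}$ has diameter at most $\eta t$. Then $\mathcal R$ is the family of
rotation groups of a $200\delta''$-separated very rotating family on some
$\delta''$-hyperbolic geodesic space.

The second is \cite[Theorem 5.3]{DGO17}. The group generated by the rotation
groups of such a family is the free product of some of them, and each of its
elements either lies in a rotation group or is loxodromic.

\begin{Lem}
There is an absolute constant $n_0\ge n_1$ such that the following holds for odd
$n\ge n_0$. Let $V$ be $n$-tame, let $\Gamma=\pi_1V$, and let $(\Gamma,S)$ be
admissible. For each conjugacy class of subgroups $\la h\ra$ with
$h\in\mathcal P$, take a copy of $BC_n$, and attach an annulus with one boundary
circle along $\iota$ and the other along a loop in $V$ representing $h$. Then
the resulting complex $\bar V$ is aspherical and $n$-tame, and
$\pi_1\bar V=\Gamma/N$.
\end{Lem}

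{\em Proof.} By Lemma 3, $E(h)=\la h\ra$ for $h\in\mathcal P$. So the subgroups
$\la h\ra$ are self-normalizing, and two distinct ones intersect trivially and
generate a non-elementary subgroup. Let
$\mathcal R=\{\la h^n\ra:h\in\mathcal P\}$.

Form the graph with vertex set $S$ in which points at distance at most $1$ are
adjacent. Its metric differs from that of $S$ by at most $2$. Hence it is
$\delta'$-hyperbolic and the sets $\Ax(h)$ are $b$-quasiconvex in it, where the
integer $b$ and the number $\delta'\ge b$ depend only on $\delta$. For
$R=\la h^n\ra$, let $Q_R$ be the $b$-neighbourhood of $\Ax(h)=\Ax(h^{-1})$ in
the graph. It is $10\delta'$-strongly quasiconvex and depends equivariantly on
$R$.

By (A3) and quasiconvexity, the intersections of the $20\delta'$-neighbourhoods
of $Q_R$ and $Q_{R'}$, $R\ne R'$, have diameters bounded in terms of $A$ and
$\delta$ alone. By (A4), the nontrivial elements of $R$ move every point of the
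graph by at least $n\varepsilon-1$. So the first quoted result applies to
$\mathcal R$ as soon as $n$ is at least some absolute constant $n_0\ge n_1$. By
the second one,
\begin{equation}\label{free}
N=\mathop{\ast}_{R\in\mathcal R_0}R
\end{equation}
for some $\mathcal R_0\subseteq\mathcal R$.

We claim that $\mathcal R_0$ contains exactly one member of each $N$-conjugacy
class in $\mathcal R$. Distinct factors in \eqref{free} are not conjugate in
$N$. The $N$-conjugates of the members of $\mathcal R_0$ form a very rotating
subfamily for the action of $N$, and they generate $N$. Apply the second quoted
result to this subfamily. A generator of any $R\in\mathcal R$ fixes a point, its
apex, so it is not loxodromic. Therefore it lies in an $N$-conjugate $R'$ of a
member of $\mathcal R_0$. Then $R=R'$, and the claim is proved.

In particular, for $h\in\mathcal P$ the subgroup $\la h^n\ra$ is a free factor
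of $N$, so it is its own centralizer in $N$. Hence
$N\cap\la h\ra=\la h^n\ra$, and $h$ has order $n$ in $\Gamma/N$.

By van Kampen's theorem, $\pi_1\bar V=\Gamma/N$. Consider the universal covering
of $\bar V$. The preimage of $V$ is an aspherical complex $V_N$ with fundamental
group $N$. Over the copy of $BC_n$ attached for $\la h\ra$ lie contractible
complexes indexed by the double cosets $N\backslash\Gamma/\la h\ra$, that is, by
the $N$-conjugacy classes of conjugates of $\la h\ra$. Each of them is joined to
$V_N$ by one annulus, along a loop representing the corresponding conjugate of
$h^n$. By \eqref{free} and the claim, the universal covering is homotopy
equivalent to $V_N$ with discs attached along a basis of the free group $N$. It
is therefore contractible.

The new groups $C_n$ inject into $\Gamma/N$. So do the fundamental groups of the
distinguished subcomplexes of $V$, since $N$ is torsion-free. The annuli have
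dimension two, so $\bar V$ is $n$-tame. Lemma 5 is proved. \qed
\smallskip

{\em Proof of Lemma A.} Let $n_0$ be given by Lemma 5. We may assume that
$z\ne0$. Representing $z$ by a singular cycle and subdividing, we find a complex
$P$ as in Lemma 2 and a map $P\to\Phi(f)$ whose image on $\wH_{k-1}$ contains
$z$. This map consists of a map $u:P\to W$, which we may take to be cellular,
and an extension $F:CP\to X$ of $fu$ to the cone on $P$, sending the apex to
$x_0$.

Let $D$, $V$, $\Gamma$, $Y$ be given by Lemma 2. Since $CP$ is contractible, the
inclusion $P\to CP$ extends to a map $\theta:D\to CP$. Extend $f$ to
$f_0:V\to X$ by using $F\theta$ on $D$ and a constant map on the two circles.
The contraction of $CP$ to its apex lifts the map $D\to V$ to a map
$D\to\Phi(f_0)$ which extends $P\to\Phi(f)$. By Lemma 2(a), the class $z$
vanishes in $\Phi(f_0)$.

By Lemma 4, we can start Coulon's induction with $(\Gamma_0,S_0)=(\Gamma,Y)$.
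Applying Lemma 5 at each step, we obtain admissible pairs $(\Gamma_i,S_i)$ and
$n$-tame aspherical complexes
$$
V=V_0\subseteq V_1\subseteq V_2\subseteq\cdots,\qquad \pi_1V_i=\Gamma_i .
$$
Condition $(*)$ says precisely that a map $V_i\to X$ extends over each new
annulus together with its copy of $BC_n$. So $f_0$ extends to a map $f'$ on the
aspherical complex $W'=\bigcup V_i$, and (b) holds.

The group $\pi_1W'$ is the direct limit of the epimorphisms
$\Gamma_i\to\Gamma_{i+1}$. It is generated by $G$ and finitely many other
elements, because $D$ is finite. The kernels of these epimorphisms are free by
\eqref{free}, so the periodic group $G$ injects into the limit.

By Lemma 4, (B2) and induction, the non-loxodromic elements of every $\Gamma_i$
have orders dividing $n$. For $g\in\Gamma_0$, choose $i$ with
$\lambda^i[g]^\infty<\varepsilon$. By (B1) and (A4), the image of $g$ in
$\Gamma_i$ is not loxodromic. Hence $\pi_1W'$ has exponent $n$. Lemma A is
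proved. \qed
\smallskip

Now let $W_0=BG$ and $f_0=f$ be as in Theorem. Well-order the homogeneous
classes in $\wH_*(\Phi(f_0))$ and apply Lemma A to their images in turn, taking
unions at limit ordinals. Asphericity, the exponent $n$ and injectivity on
fundamental groups all pass to ascending unions. We obtain $W_1\supseteq W_0$
and an extension $f_1:W_1\to X$ for which
$\wH_*(\Phi(f_0))\to\wH_*(\Phi(f_1))$ is zero.

Repeat this to get $W_0\subseteq W_1\subseteq W_2\subseteq\cdots$, with union
$W_\infty$ and limit map $f_\infty$. Then $W_\infty=BH$, where $H$ has exponent
$n$ and contains $G$. A singular cycle in $\Phi(f_\infty)$ projects to a compact
subset of $W_\infty$, so it lies in some $\Phi(f_i)$. If it is a reduced cycle,
it bounds in $\Phi(f_{i+1})$. Thus $f_\infty$ is acyclic.

Suppose that $X$ and $\pi_1W_i$ are countable. Then $\Phi(f_i)$ has countably
many components and countable homotopy groups, hence countable homology. So
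$W_{i+1}$ is built by countably many applications of Lemma A, and
$\pi_1W_{i+1}$ is countable. It follows that $H$ is countable when $G$ and $X$
are. This completes the proof of Theorem. \qed

\section{Proofs of Proposition and Corollaries}

We start with Proposition. An acyclic map $BG\to X$ has connected homotopy
fibre, so every element of $\pi_1X$ is the image of some $g\in G$. If $g^m=1$,
then the homomorphism $C_m\to G$ taking a generator to $g$ gives a map
$$
BC_m\to BG\to X
$$
which sends that generator to the given element of $\pi_1X$. When $G$ has
exponent $n$, take $m=n$ to obtain $(*)$. When $X$ is finite-dimensional, every
based map $BC_m\to X$ is null-homotopic by Miller's theorem
\cite[Theorem A]{M84}. So if $G$ is also periodic, then $\pi_1X$ is trivial.
\qed
\smallskip

To prove Corollary 1, note that a simply connected complex satisfies $(*)$, and
apply Theorem with $G$ trivial. For its second assertion, take for $X$ the wedge
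of the Moore spaces $M(A_i,i)$, $i\ge2$. The group $H$ is perfect because
$H_1(H)\cong H_1(X)=0$. \qed
\smallskip

Corollary 2 is the case of Theorem in which $X$ is a point. \qed

\begin{thebibliography}{[DGO17]}

\bibitem[BDH80]{BDH80} G. Baumslag, E. Dyer and A. Heller,
{\em The topology of discrete groups}, J. Pure Appl. Algebra {\bf 16}(1980), 1--47.

\bibitem[B07]{B07} I. Belegradek,
{\em Aspherical manifolds with relatively hyperbolic fundamental groups},
Geom. Dedicata {\bf 129}(2007), 119--144.

\bibitem[BK01]{BK01} A.J. Berrick and P.H. Kropholler,
{\em Groups with infinite homology}, Progr. Math. {\bf 196}(2001), 27--33.

\bibitem[BM92]{BM92} A.J. Berrick and C.F. Miller III,
{\em Strongly torsion generated groups}, Math. Proc. Cambridge Philos. Soc.
{\bf 111}(1992), 219--229.

\bibitem[BH99]{BH99} M.R. Bridson and A. Haefliger,
{\em Metric spaces of non-positive curvature}, Springer-Verlag, 1999.

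\bibitem[Br82]{Br82} K.S. Brown, {\em Cohomology of groups}, Springer-Verlag, 1982.

\bibitem[CD95]{CD95} R.M. Charney and M.W. Davis,
{\em Strict hyperbolization}, Topology {\bf 34}(1995), 329--350.

\bibitem[CL63]{CL63} D.E. Cohen and R.C. Lyndon,
{\em Free bases for normal subgroups of free groups},
Trans. Amer. Math. Soc. {\bf 108}(1963), 526--537.

\bibitem[C16]{C16} R. Coulon,
{\em Partial periodic quotients of groups acting on a hyperbolic space},
Ann. Inst. Fourier {\bf 66}(2016), 1773--1857; numbering as in arXiv:1311.0855.

\bibitem[CG19]{CG19} R. Coulon and D. Gruber,
{\em Small cancellation theory over Burnside groups},
Adv. Math. {\bf 353}(2019), 722--775.

\bibitem[DGO17]{DGO17} F. Dahmani, V. Guirardel and D. Osin,
{\em Hyperbolically embedded subgroups and rotating families in groups acting on
hyperbolic spaces}, Mem. Amer. Math. Soc. {\bf 245}(2017), no. 1156.

\bibitem[DJW01]{DJW01} M.W. Davis, T. Januszkiewicz and S. Weinberger,
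{\em Relative hyperbolization and aspherical bordisms},
J. Differential Geom. {\bf 58}(2001), 535--541.

\bibitem[DG08]{DG08} T. Delzant and M. Gromov,
{\em Courbure m\'esoscopique et th\'eorie de la toute petite simplification},
J. Topol. {\bf 1}(2008), 804--836.

\bibitem[G87]{G87} M. Gromov, {\em Hyperbolic groups}, in Essays in group theory,
Springer-Verlag, 1987, 75--263.

\bibitem[KT76]{KT76} D.M. Kan and W.P. Thurston,
{\em Every connected space has the homology of a $K(\pi,1)$},
Topology {\bf 15}(1976), 253--258.

\bibitem[L13]{L13} I.J. Leary, {\em A metric Kan--Thurston theorem},
J. Topol. {\bf 6}(2013), 251--284.

\bibitem[M84]{M84} H. Miller,
{\em The Sullivan conjecture on maps from classifying spaces},
Ann. of Math. {\bf 120}(1984), 39--87.

\bibitem[Mo26]{Mo26} P. Moravec,
{\em Uniform exponent bounds for integral group homology}, arXiv:2608.22913.

\bibitem[O89]{O89} A.Yu. Ol'shanskii,
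{\em Geometry of defining relations in groups}, Nauka, Moscow, 1989;
English translation, Kluwer, 1991.

\bibitem[On20]{On20} P. Ontaneda, {\em Riemannian hyperbolization},
Publ. Math. IHES {\bf 131}(2020), 1--72.

\bibitem[PS24]{PS24} N. Petrosyan and B. Sun,
{\em Cohomology of group theoretic Dehn fillings II}, Adv. Math. {\bf 437}(2024).

\bibitem[S20]{S20} B. Sun,
{\em Cohomology of group theoretic Dehn fillings I: Cohen--Lyndon type theorems},
J. Algebra {\bf 542}(2020), 277--307.

\bibitem[Sw60]{Sw60} R.G. Swan,
{\em The nontriviality of the restriction map in the cohomology of groups},
Proc. Amer. Math. Soc. {\bf 11}(1960), 885--887.

\bibitem[W15]{W15} D. Witte Morris, {\em Introduction to arithmetic groups},
Deductive Press, 2015.

\end{thebibliography}
\end{document}
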